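# Lattice gas in a random medium with open boundaries: non-equilibrium fluctuations and long range correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exclusion process in a bounded i.i.d. random field of arbitrary strength, in dimension $d\ge3$, driven by reservoirs and started from a local Gibbs state. We prove that, for almost every field, the density fluctuations around the quenched mean converge to the Gaussian process predicted by fluctuating hydrodynamics. The covariances converge as well, which gives a microscopic derivation of the long range correlations of this nongradient system. No smallness is assumed of the field, the initial profile or the boundary drive.

## 1 Introduction

A diffusive system kept out of equilibrium by reservoirs is described at first order by a hydrodynamic equation. Its long range correlations appear only at the next order, that of the central limit theorem [Sp]. There the density should follow the linearized hydrodynamic equation, forced by a conservative white noise. Deriving this from the particle dynamics is a central problem of the subject, see [KL, Chapter 11].

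Out of equilibrium this has been done for models with duality, for example in [LMO] and, with bond disorder in one dimension, in [JL]. It has also been done for one-dimensional Ginzburg–Landau models [CY] and for weakly perturbed exclusion in $d\le3$ [JM]. Recently Landim and Sethuraman [LS] treated gradient exclusion processes with nonlinear diffusivity in $d\le3$. They list $d\ge4$ and nongradient systems as open. For nongradient systems, equilibrium fluctuations [F] and quantitative hydrodynamics [FGW] are available, but we know of no published central limit theorem out of equilibrium.

Here we prove one for the lattice gas with site disorder, in every dimension $d\ge3$. The hydrodynamic limit of this model is due to Faggionato and Martinelli [FM] and Quastel [Q] on the torus, and to Mourragui and Orlandi [MO] with reservoirs. The model is nongradient, and its Gibbs measures are neither translation invariant nor exchangeable.

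We write a fluctuation as a martingale built from the backward Kolmogorov equation, and we homogenize that equation under the true law of the process, which is not explicit. The main tool is a quadratic Lyapunov functional, differentiated in the spirit of [BE]. It is an average of block variances over many scales, which makes it coercive for any strength of the field. A correction, which transports the fluctuations of the field, removes a term that would be too large by a factor $N$. We also need a Hardy inequality valid for every measure of finite energy.

Several ingredients are borrowed. Correctors go back to [V], corrected local Gibbs states to [FUY], and two-scale limits to homogenization theory [A]. Two-scale expansions of the semigroup are used in equilibrium in [GY]. Differentiation of the conductivity in the density is related to [B] and [GGMN]. Further credits are given where they apply.

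## 2 The model and the main results

### 2.1. The model

Let $d\ge3$, $\Lambda=[-1,1]\times\mathbb T^{d-1}$ and $\Lambda_N=\{-N,\dots,N\}\times\mathbb T_N^{d-1}$, with boundaries $\Gamma$ and $\Gamma_N=\{x_1=\pm N\}$. We write $Q(x,r)$ for the ball in the supremum norm. Under $\mathbb P$, the variables $(\alpha_x)_{x\in\mathbb Z^d}$ are i.i.d. and bounded. They are read on the cylinder by identifying $\mathbb T_N$ with $\{0,\dots,N-1\}$. For a chemical potential $\lambda$ put
$$p_x(\lambda)=\frac{e^{\alpha_x+\lambda}}{1+e^{\alpha_x+\lambda}},\qquad \chi_x=p_x(1-p_x),\qquad \rho(\lambda)=\mathbb E\,p_0,\qquad\chi(\lambda)=\mathbb E\,\chi_0 ,$$
and let $\pi_\lambda$ be the product measure with marginals $p_x(\lambda)$.

Fix $\gamma\in W^{2,d+3}(\Lambda)$ with smooth restriction to $\Gamma$, and let $\gamma_x=\gamma(x/N)$. A particle jumps from $x$ to an empty neighbour $y$ at rate $e^{(\alpha_y-\alpha_x)/2}$. At $x\in\Gamma_N$ a particle is created at rate $e^{(\alpha_x+\gamma_x)/2}$ and removed at rate $e^{-(\alpha_x+\gamma_x)/2}$. Call $L$ the generator. The process $\eta(t)$ has generator $N^2L$ and starts from the product measure $\nu$ with marginals $p_x(\gamma_x)$. Its law at time $t$, for fixed $\alpha$, is $\mu_t$.

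For a function $F$ of the configuration and $x\ne y$, set
$$D_xF=F|_{\eta_x=1}-F|_{\eta_x=0},\qquad D_{xy}=D_xD_y,\qquad \nabla_{xy}F=F|_{(\eta_x,\eta_y)=(0,1)}-F|_{(\eta_x,\eta_y)=(1,0)}.$$
Then
$$D_yF-D_xF=\nabla_{xy}F+(\eta_x-\eta_y)D_{xy}F.\tag{2.1}$$
A *move* $b$ is either a bond $(x,y)=(x,x+e_i)$, with $\nabla_b=\nabla_{xy}$, or a flip $\{x\}\subset\Gamma_N$, with $\nabla_b=D_x$. Thus $L=\sum_bL_b$ with $L_bF=W_b\nabla_bF$, where $W_b$ is the signed rate of the move.

### 2.2. The macroscopic equation

A *local potential* of slope $q\in\mathbb R^d$ is a formal sum
$$\zeta=\sum_{x\in\mathbb Z^d}(q\cdot x)\eta_x+\sum_{x\in\mathbb Z^d}\tau_xY,$$
where $Y(\alpha,\eta)$ is local and continuous and $\tau_x$ is the shift. Let $\langle\cdot\rangle$ denote expectation under $\mathbb P(d\alpha)\pi_\lambda(d\eta)$. Let $c_b=\sqrt{\chi_x\chi_y}$, which is the mean rate of jumps from $x$ to $y$ under $\pi_\lambda$. Write $\sum'$ for the sum over the $d$ bonds $b=(x,y)=(0,e_i)$. The conductivity is defined by
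$$\sigma(\lambda)|q|^2=\inf_{\zeta\text{ of slope }q}\mathcal E(\zeta,\zeta),\qquad \mathcal E(\theta,\zeta)={\sum}'\langle c_b\nabla_b\theta\,\nabla_b\zeta\rangle .$$
It is a scalar by lattice symmetry, and $\mathsf D=\sigma/\chi$ is the diffusion coefficient.

We use the following known results. As a function of the density, $\mathsf D$ is bounded above and below and extends continuously to $[0,1]$ ([FM]; [Q, Theorem 1 and the comments after it]). By [MO, Theorem 2.1], for almost every $\alpha$ the empirical measures are tight, and their limit points are weak solutions of $\partial_t\rho=\nabla\cdot(\mathsf D\nabla\rho)$ with initial and boundary values $\rho(\gamma)$.

Since $\mathsf D$ is scalar, the $H^{-1}$ distance between two solutions decreases, so the solution is unique. Write it as $\rho(\lambda(t,X))$. Then
$$\chi(\lambda)\partial_t\lambda=\nabla\cdot(\sigma(\lambda)\nabla\lambda),\qquad\lambda(0,\cdot)=\gamma,\qquad\lambda|_\Gamma=\gamma.\tag{2.2}$$
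Proposition 3.1 shows that $\sigma$ is locally Lipschitz. The function $U=\int_0^\lambda\sigma$ solves $\partial_tU=\mathsf D\Delta U$. The Hölder and $L^p$ estimates of [LSU] therefore give $\lambda\in W^{2,1}_{d+3}$, so that $\nabla\lambda$ is bounded and continuous.

Let $G$ be smooth and vanish on $\Gamma$. We denote by $g_s=S_{s,t}G$ the solution, also in $W^{2,1}_{d+3}$, of the adjoint linearized equation
$$\chi(\lambda)\partial_sg+\sigma(\lambda)\Delta g=0\quad(s<t),\qquad g_t=G,\qquad g|_\Gamma=0.\tag{2.3}$$

### 2.3. The main results

The quenched fluctuation field is
$$\mathcal Y^N_t(G)=N^{-d/2}\sum_{x\in\Lambda_N}G(x/N)\big(\eta_x(t)-\mu_t(\eta_x)\big).$$

**Theorem 2.1.** *Let $d\ge3$. For $\mathbb P$-almost every $\alpha$, the finite-dimensional distributions and the covariances of $\mathcal Y_t^N(G)$, for $t\ge0$ and smooth $G$ vanishing on $\Gamma$, converge to those of the centred Gaussian process with*
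$$\operatorname{Cov}(\mathcal Y_t(G),\mathcal Y_{t'}(G'))=\int_\Lambda\chi(\gamma)\,g_0g_0'+2\int_0^{t\wedge t'}\!\!\!\int_\Lambda\sigma(\lambda)\,\nabla g_s\cdot\nabla g'_s\,dX\,ds,\tag{2.4}$$
*where $g_s=S_{s,t}G$ and $g'_s=S_{s,t'}G'$.*

In other words, $\partial_t\mathcal Y=\Delta(\mathsf D\mathcal Y)+\nabla\cdot(\sqrt{2\sigma}\,\dot{\mathcal W})$ with $\dot{\mathcal W}$ a space-time white noise. The proof also bounds the variance of nonlinear observables, with the optimal order in $N$.

**Theorem 2.2.** *For every $T$ there is a constant $C$ such that, almost surely, for all large $N$, all $t\le T$ and all $F$,*
$$\operatorname{Var}_{\mu_t}(F)\le CN^d\max_{x,\eta}|D_xF(\eta)|^2 .$$

**Corollary 2.3** (Long range correlations). *For $t=t'$ the limit (2.4) equals*
$$\int_\Lambda\chi(\lambda_t)GG'-\int_0^t\!\!\int_\Lambda\Big[\partial_s\chi(\lambda)\,g_sg_s'+\nabla\sigma(\lambda)\cdot\nabla(g_sg'_s)\Big]dX\,ds .$$
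*If $\gamma=\bar\lambda$ is the stationary solution of (2.2) and $S_s=e^{s\mathsf D(\bar\lambda)\Delta}$ is the Dirichlet semigroup, this converges as $t\to\infty$ to*
$$\int_\Lambda\chi(\bar\lambda)GG'-\int_0^\infty\!\!\int_\Lambda\nabla\sigma(\bar\lambda)\cdot\nabla(S_sG\,S_sG')\,dX\,ds .$$

The last expression is the steady state covariance predicted by fluctuating hydrodynamics. We obtain it by letting $N\to\infty$ and then $t\to\infty$. We do not prove that these two limits can be exchanged, and we do not treat $d\le2$.

## 3 Strategy of proof and basic estimates

### 3.1. The steps to prove Theorem 2.1

Fix $T$, and let $M=\|\gamma\|_\infty$. All chemical potentials lie in $[-M,M]$. Constants may depend on $d,\mathbb P,\gamma,T,G$, but not on $N$ or $\alpha$. The symbols $E$ and $\|\cdot\|$ denote expectation and $L^2$ norm under $\mu_t$, and $\iint$ is the integral over $[0,T]\times\Lambda$. Put
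$$\mathcal N(F)=\sum_x\|D_xF\|^2,\qquad\mathcal D(F)=\sum_b\|\nabla_bF\|^2,\qquad\mathcal G_x(F)=\sum_{b\not\ni x}\|\nabla_bD_xF\|^2,$$
$$\mathcal G=\sum_x\mathcal G_x,\qquad |||F|||^2=N^{2-d}\int_0^T(\mathcal D+\mathcal G)(F_t)\,dt .$$

**Correctors.** On local potentials define
$$\mathcal F(\theta,\zeta)={\sum}'\sum_{z\notin b}\langle c_b\chi_z\,D_z\nabla_b\theta\,D_z\nabla_b\zeta\rangle,\qquad \mathcal C(\theta,\zeta)={\sum}'\langle c_b(p_y-p_x)\nabla_b\theta\,D_{xy}\zeta\rangle,$$
$$\begin{aligned}\beta(\theta,\zeta)={\sum}'\Big\langle c_b\Big[&(1-p_x-p_y)\nabla_b\theta\nabla_b\zeta+\sum_{z\notin b}\chi_z'D_z\nabla_b\theta D_z\nabla_b\zeta\\&+(\chi_y-\chi_x)(D_{xy}\theta\nabla_b\zeta+\nabla_b\theta D_{xy}\zeta)\Big]\Big\rangle .\end{aligned}$$
Let $\mathcal H_\lambda$ be the completion of the local potentials for $\|\zeta\|_\lambda^2=(\mathcal E+\mathcal F)(\zeta,\zeta)$. By Lemma 3.7 below, $D_{0z}\zeta$, the slope, $\mathcal C$ and $\beta$ are continuous on $\mathcal H_\lambda$. The operator $\mathsf K=\sum_z\chi_zD_z$ sends local potentials to local potentials of slope zero, and
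$$\nabla_b\mathsf K\zeta=\sum_{z\notin b}\chi_zD_z\nabla_b\zeta+(\chi_x-\chi_y)D_{xy}\zeta.\tag{3.1}$$

**Proposition 3.1.** *There is a unique $\theta^q\in\mathcal H_\lambda$ of slope $q$ that is $\mathcal E$-orthogonal to the local potentials of slope zero. It has the following properties, locally uniformly in $\lambda$.*

*(a) $\|\theta^q\|_\lambda\le C|q|$. If $\zeta\in\mathcal H_\lambda$ has slope $q'$, then $\mathcal E(\theta^q,\zeta)=(\mathcal E+\mathcal F+\mathcal C)(\theta^q,\zeta)=\sigma\,q\cdot q'$.*

*(b) $\sigma$ is locally Lipschitz, and $\beta(\theta^q,\theta^{q'})=\sigma'(\lambda)\,q\cdot q'$ for almost every $\lambda$.*

*(c) For local $\zeta$ and any $Y(\alpha,\eta)$, $|\langle Y\,D_0L\zeta\rangle|\le C\|Y\|_1\|\zeta-\theta^q\|_\lambda$, where $\|Y\|_1^2=\langle Y^2\rangle+\sum_b\langle(\nabla_bY)^2\rangle$.*

*(d) For some $\epsilon_0>0$, $\mathbb E\big[\pi_\lambda((\nabla_b\theta^q)^2)^{1+\epsilon_0}\big]\le C|q|^{2+2\epsilon_0}$.*

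The proof is in the Appendix. A *trial function* is
$$V_t=\sum_x\phi(t,x/N)\eta_x+N^{-1}\sum_x\tau_xY(t,x/N),$$
where $\phi$ is smooth and $Y$ is a finite linear combination of local continuous functions, with smooth coefficients vanishing near $\Gamma$. Let $\zeta^V(t,X)$ be the potential with slope $\nabla\phi$ and local part $Y$. For $f=\lambda$ or $f=g=S_{\cdot,T}G$, and for $\phi=f$ on $\Gamma$, set
$$\delta(V,f)^2=\|\phi-f\|^2_{H^1((0,T)\times\Lambda)}+\iint\|\zeta^V-\theta^{\nabla f}\|^2_{\lambda(t,X)} .$$
This can be made arbitrarily small with $\phi$ uniformly bounded (see the Appendix).

**The law of the process.** Let $h_t=\log\mu_t(\eta)-\sum_x\alpha_x\eta_x$. For a flip $b=\{x\}$ we use the convention $\nabla_bh=D_xh-\gamma_x$, and likewise for trial functions approximating $h$.

**Proposition 3.2.** *$|||h|||\le C$, and almost surely $\limsup_N|||h-V|||\le C\delta(V,\lambda)$ for every trial function $V$.*

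**Stability.** For a time-dependent function $w$ write $|Dw|_\infty=\sup_{t,x,\eta}|D_xw_t|$.

**Proposition 3.3.** *Almost surely, for large $N$, there are symmetric bilinear forms $\mathcal J_t$ with $c\,\mathcal N(w)\le\mathcal J_t(w,w)\le C\mathcal N(w)$ such that*
$$\frac d{dt}\mathcal J_t(w,w)\ge cN^2(\mathcal D+\mathcal G)(w)+2\mathcal J_t\big(w,(\partial_t+N^2L)w\big)-CN^2\mathcal R(w).\tag{3.2}$$
*Here $\mathcal R\ge0$ and $N^{2-d}\int_0^T\mathcal R(w)\,dt\le C|Dw|_\infty^2$. If $|Dw|_\infty$ and $|||w|||$ stay bounded as $N\to\infty$, then, with $C$ independent of these bounds,*
$$\limsup_NN^{2-d}\int_s^T\mathcal R(w)\,dt\le C\limsup_NN^{-d}\int_s^T\mathcal N(w)\,dt.\tag{3.3}$$

**Consistency.** The last step shows that trial functions nearly solve the backward equation.

**Proposition 3.4.** *Almost surely, if $|Dw|_\infty+|||w|||\le B_0$, then*
$$\limsup_N\Big|N^{-d}\int_s^T\mathcal J_t\big(w,(\partial_t+N^2L)V\big)dt\Big|\le CB_0\,\delta(V,g).$$

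### 3.2. Basic estimates

**Lemma 3.5** (Maximum principles). *We have $|D_xh_t|\le M$. If $(\partial_t+N^2L)v=0$, then $\max_{x,\eta}|D_xv_t|$ is nondecreasing in $t$.*

*Proof.* Let $f=e^h$ and $D^a_xf=f|_{\eta_x=1}-af|_{\eta_x=0}$ for $a>0$. We list the contributions to $\partial_tD^a_xf$.

- A move not containing $x$ acts on $D_x^af$ by the same matrix as on $f$. Its off-diagonal entries are nonnegative.
- The bond $\{x,y\}$ contributes, at $\eta_y=i$, a positive multiple of $D^a_yf|_{\eta_x=i}-D^a_xf|_{\eta_y=i}$.
- The flip at $x$ contributes a positive multiple of $(e^{\gamma_x}-a)f|_{\eta_x=0}-D^a_xf$.

Hence $D^a_xf\ge0$ is preserved for $a=e^{-M}$, and $D^a_xf\le0$ is preserved for $a=e^M$. For $v$, reverse time and take $a=1$. The flip then contributes a negative multiple of $D_xv$. ∎

Thus $\mu_t$ has *finite energy*: changing $k$ spins changes $\mu_t(\eta)$ by a factor at most $C^k$. We use this without comment. Let $J_b$ be the conditional expectation of $W_b$ given the spins off $b$. Then
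$$E[L_bF]=E[J_b\nabla_bF],\qquad J_b=-\hat c_b\nabla_bh,\qquad C^{-1}\le\hat c_b\le C .$$
The relative entropy $\mathsf H=H(\mu_t|\nu)$ satisfies
$$\frac{d\mathsf H}{dt}=-N^2\sum_bE[\hat c_b(\nabla_bh)^2]-N^2\sum_{b=(x,y)}E[J_b](\gamma_y-\gamma_x).\tag{3.4}$$
Since $\gamma$ is Lipschitz, it follows that $N^{2-d}\int_0^T\mathcal D(h)\,dt\le C$.

**Lemma 3.6** (Moving a particle). *Let $z_0,\dots,z_m$ be a self-avoiding path with bonds $b_1,\dots,b_m$.*

*(a) Under a product measure with bounded field, $\|\nabla_{z_0z_m}F\|\le C\sum_i\|\nabla_{b_i}F\|$. Under $\mu_t$, $\|\nabla_{z_0z_m}h\|\le C\sum_i(\|\nabla_{b_i}h\|+N^{-1})$.*

*(b) Under any measure of finite energy, $\|\nabla_{z_0z_m}F\|\le C\sum_i\log^{1/4}(i+1)\,\|\nabla_{b_i}F\|$.*

*Proof.* For distinct sites $z,c,z'$, with $(c\,z)$ the exchange of two spins,
$$\nabla_{zz'}F=(\nabla_{zc}F)\circ(c\,z')+(\nabla_{cz'}F)\circ(c\,z).\tag{3.5}$$

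(a) This is Quastel's argument [Q, Section 5]. Apply (3.5) with $c$ an interior site of largest field, and repeat on the two subpaths. Each bond occurs once, composed with a permutation. That permutation shifts the field along two chains of sites, namely the successive left endpoints and the successive right endpoints. Along each chain the field is monotone after the first site. So the permuted measure has bounded density. For the bound on $h$, apply this to $F=(d\mu_t/d\nu)^{1/2}$ under $\nu$.

(b) Cut the interior of the path into consecutive cells $I_1,\dots,I_n$ of sizes $r_i=4\lceil2\log_2(i+1)\rceil$, leaving fewer than $r_{n+1}$ sites unused. Put $I_0=\{z_0\}$ and $I_{n+1}=\{z_m\}$. We claim that
$$\|\nabla_{z_0z_m}F\|\le C\sum_{j=0}^n\max_{z\in I_j,\,z'\in I_{j+1}}\|\nabla_{zz'}F\|.\tag{3.6}$$

Let $q_i(k)=0$ for $k<r_i/4$, and $q_i(k)=\min(1,2^{k-r_i/2})$ otherwise. Given $\eta$, choose sites $Z_i\in I_i$ independently as follows. If $I_i$ holds $k$ particles, then $Z_i$ is a uniform occupied site with probability $q_i(k)$, and a uniform empty site otherwise. Each site is chosen with probability at most $4/r_i$.

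Let $Z_0=z_0$ be occupied and $Z_{n+1}=z_m$ be empty. Move the particle of the last occupied $Z_i$ through $Z_{i+1},Z_{i+2},\dots$ to $z_m$. Then move the preceding particle to the place just vacated, and so on. Each hop $Z_j\to Z_{j+1}$ is made exactly once, so
$$\nabla_{z_0z_m}F(\eta)=\sum_j\nabla_{Z_jZ_{j+1}}F(\eta^{(j)}).$$
Here $\eta^{(j)}$ differs from $\eta$ only at $z_0,z_m,Z_j,Z_{j+1}$ and at two emptied sites $Z_a,Z_{a'}$. The index $a$ is the last occupied one with $a\le j$, and $a'$ is the first occupied one with $a'>j$.

Fix $\eta^{(j)},Z_j,Z_{j+1}$, and let $k_i$ be the cell counts of $\eta^{(j)}$. By finite energy, the total probability of all preimages is at most $C\mu(\eta^{(j)})/(|I_j||I_{j+1}|)$, times
$$2+\sum_{1\le a<j}\frac{r_a-k_a}{k_a+1}\,q_a(k_a+1)\prod_{a<i<j}(1-q_i(k_i)),$$
times the analogous factor for $a'$. The factor in front of the product is at most $8q_a(k_a)+4(a+1)^{-2}$. The first part telescopes and the second is summable, so the sum is bounded. Minkowski's inequality gives (3.6).

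Suppose now that (b) holds for all paths with nondecreasing weights $\varphi(i)$. By (3.6) it then holds with weights $C\varphi(C\log(i+2))$. By (3.5) it holds with $\varphi(i)=C^i$. Three iterations give a power of $\log\log(i+16)$, which suffices. ∎

**Lemma 3.7** (Hardy inequality). *For a measure of finite energy, a site $y$, a site $z\ne y$ and an integer $K\ge1$,*
$$\|D_zF\|^2\le C\sum_{b\not\ni y}\|\nabla_bF\|^2,\qquad\frac1K\sum_{k=1}^K4^{-k}\!\!\sum_{0<|z-y|\le2^k}\!\!\|D_zF\|^2\le\frac C{\sqrt K}\sum_{b\not\ni y}\|\nabla_bF\|^2.$$
*The same holds on $\mathbb Z^d$ if $\|D_zF\|\to0$ as $z\to\infty$.*

*Proof.* We have $D_zF|_{\eta_{z'}=i}=D_{z'}F|_{\eta_z=i}-\nabla_{zz'}F$. Use this with Lemma 3.6(b) along a path from $z$ to $z'\in\Gamma_N$, or to infinity, that avoids $y$ and stays within bounded distance of a straight line. Averaging over the directions in a cone gives
$$\|D_zF\|\le C\sum_{b\not\ni y}\frac{\log^{1/4}(2+|b-z|)}{(1+|b-z|)^{d-1}}\,\|\nabla_bF\|.$$
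The kernel is square summable because $d\ge3$. This proves the first bound.

For the second, let $e_j^2$ be the sum of $\|\nabla_bF\|^2$ over moves at distance of order $2^j$ from $y$. We bound the contribution of these moves to $2^{-k}(\sum_{0<|z-y|\le2^k}\|D_zF\|^2)^{1/2}$.

- If $j\le k+2$, it is at most $Ck^{1/4}2^{j-k}e_j$. This follows from the Hardy–Littlewood–Sobolev inequality $\ell^{2_*}\to\ell^2$, where $2_*=2d/(d+2)$, and from Hölder's inequality.
- If $j>k+2$, it is at most $Cj^{1/4}2^{-(j-k)/2}e_j$, by Cauchy–Schwarz.

The total is at most $Ck^{1/4}\sum_j2^{-|j-k|/3}e_j$. Square and sum over $k\le K$. ∎

It is convenient to add *ghost sites*, the points of $\mathbb Z\times\mathbb T_N^{d-1}$ outside $\Lambda_N$. They carry independent frozen spins of mean $p_x(\gamma_x)$, with $\gamma$ extended as a constant in the first coordinate. Observables $w$ do not depend on them. For a bond $b$ let $\bar b=b$. For a flip $\{x\}$ let $\bar b$ consist of $x$ and its ghost neighbour.

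For a finite set $S$ define, with maxima over $z\ne z'$ in $S$ and over the spins in $S$,
$$\omega_S(F)=\max\big(|\nabla_{zz'}F|+|D_{zz'}F|\big),\qquad|F|_S=\max|D_zF|.$$
As a function of the spins in $S$, $F$ is within $C_{|S|}\omega_S(F)$ of an affine function of $n_S=\sum_{z\in S}\eta_z$. If $S\subset Q(x,R)$, Lemmas 3.6 and 3.7 give
$$\|\omega_S(F)\|^2\le C_{|S|}\Big(\sum_{z\in S}\mathcal G_z(F)+R^C\sum_{b\subset Q(x,R)}\|\nabla_bF\|^2\Big).\tag{3.7}$$
For $F=h$ one must add $C_{|S|}R^2N^{-2}$ on the right.

Next we differentiate local functionals. Let $B$ be finite, and let $m$ be the conditional law of the spins in $B$ given the others. Regard $w$ as a function of the spins in $B$. Let $\Phi(m,w)$ be $C^2$ in $m$, and either independent of $w$ or a quadratic form in $w$ modulo constants. Its polarization is $\Phi(m;w,w')$. Define the first variation
$$\Psi=\Phi+\partial_m\Phi\cdot(\delta_{\eta_B}-m).$$

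**Lemma 3.8.** *With $r=(\partial_t+N^2L)w$,*
$$\frac d{dt}E\Phi=2E\Phi(m;w,r)+N^2\sum_bT_b,\qquad T_b=E[J_b\nabla_b\Psi]-2E\Phi(m;w,L_bw).$$
*If $b\cap B=\emptyset$, and primes denote values after the move $b$, then*
$$T_b=E\Big[|W_b|\Big(\Phi(m,w'-w)-\big\{\Phi(m,w')-\Phi(m',w')-\partial_m\Phi(m',w')\cdot(m-m')\big\}\Big)\Big].\tag{3.8}$$
*If $\Phi$ does not depend on $w$, the polarized terms and $\Phi(m,w'-w)$ are absent.*

*Proof.* $\Psi$ is the derivative of $E\Phi$ with respect to $\mu_t(\eta)$. This gives the first formula. If $b\cap B=\emptyset$, then $W_b$ does not depend on the spins in $B$. Integrating $\Psi'-\Psi$ against $m$ gives $\Phi(m,w')-\Phi(m,w)$ minus the expression in braces. Subtracting $2\Phi(m;w,w'-w)$ gives (3.8). ∎

In (3.8), $|m-m'|\le C\sum_{z\in B}\max_{\eta_B}|\nabla_bD_zh|$.

**Lemma 3.9** (Higher integrability). *Let $s_b^2=1+N^2\int_0^T\|\nabla_bh\|^2dt$. There is $\epsilon_0>0$ such that $\sum_bs_b^{2+2\epsilon_0}\le CN^d$.*

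*Proof.* Let $1\le r\le N/10$ and $Q_r=Q(x_0,r)\cap\Lambda_N$. We show that
$$\sum_{b\subset Q_r}s_b^2\le\frac Cr\Big(\sum_{b\subset Q_{2r}}s_b^2\Big)^{1/2}\Big(\sum_{b\subset Q_{2r}}s_b^{2_*}\Big)^{1/2_*}.\tag{3.9}$$
By Young's inequality, (3.9) bounds the mean of $s^2$ on $Q_r$ by a small multiple of its mean on $Q_{2r}$, plus $C(\text{mean of }s^{2_*}\text{ on }Q_{2r})^{2/2_*}$. Gehring's lemma [G, Chapter V, Proposition 1.1], applied after reflection across $\Gamma_N$, then bounds the normalized $\ell^{2+2\epsilon_0}$ norm of $s$ by its normalized $\ell^2$ norm. The latter is bounded by (3.4).

Suppose first that $Q_{2r}\cap\Gamma_N=\emptyset$. Take $B=Q_{r'}$ with $r\le r'<2r$. Let $\Pi_B$ be the average under the canonical Gibbs measure in $B$, and let $h^B=\log\Pi_Be^h$. The functional $E[h-h^B]$ lies in $[0,Cr^d]$. It is given by a convex $\Phi(m)$ whose first variation is $h-h^B$. By Lemma 3.8, moves outside $B$ decrease it, and therefore
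$$\sum_{b\subset B}s_b^2\le Cr^d+C\sum_{b\text{ crossing }\partial B}s_b\Big(N^2\int_0^T\|\nabla_bh^B\|^2dt\Big)^{1/2}.\tag{3.10}$$

To estimate the last term, we couple the canonical measures with $n$ and $n+1$ particles (compare [CDL]). Draw independent sets $A$ and $A'$ from them, and choose $z$ uniformly in $A'\setminus A$. The involution $(A,A',z)\mapsto(A'\setminus z,A\cup z,z)$ preserves the joint law. Hence $A\cup z$ is canonical. Exchanging two sites outside $A$ shows that the probabilities $k(z|A)$ of the possible $z$ are comparable. So $k(z|A)\le C/(|B|-n)$.

Let $b$ join $x\in B$ to $y\notin B$, and take $\eta_x=0$, $\eta_y=1$, $n_B=n$. By the coupling, $\pm\nabla_bh^B$ is the logarithm of the conditional expectation of $\sum_zk(z|A)e^{\nabla_{yz}h}$, given $n_B$ and the spins outside $B$. By finite energy, the conditional probability of $\eta_x=0$ is at most $C(|B|-n)/|B|$. Therefore
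$$\|\nabla_bh^B\|^2\le\frac C{|B|}\sum_{z\in B}\|\nabla_{yz}h\|^2.\tag{3.11}$$

Put $Is(y)=\sum_{b\subset Q_{2r}}s_b(1+|b-y|)^{1-d}$. Average Lemma 3.6(a) over paths through a uniform point of $Q_{2r}$. This gives $(N^2\int\|\nabla_{yz}h\|^2dt)^{1/2}\le C(Is(y)+Is(z))$. Now average (3.10) over $r'$ and use $\|Is\|_{\ell^2}\le C\|s\|_{\ell^{2_*}}$. Since $s\ge1$, we obtain (3.9).

If $Q_{2r}$ meets $\Gamma_N$, define $h^B$ by resampling $B$ according to $\nu$ instead. Then (3.10) still holds, and $\|\nabla_bh^B\|\le C\|D_yh-\gamma_y\|+C/N$. Paths from $y$ to the reservoirs bound the corresponding time integral in (3.10) by $CIs(y)$. We conclude in the same way. ∎

### 3.3. Proof of Proposition 3.2

**Step 1: second derivatives.** Let $\mathsf H_x=E\,H(m_x|\nu_x)$ be the conditional relative entropy of the spin at $x$. Its first variation is $\Psi_x=\log(m_x/\nu_x)(\eta_x)$. For $b=(x,y)$, the mean value theorem gives
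$$\nabla_b(\Psi_x+\Psi_y)=\nabla_bh-(\gamma_y-\gamma_x)+(\tilde p_y-\tilde p_x)D_{xy}h .$$
Here $\tilde p_x$ is $p_x$ evaluated between the values of $D_xh$ at $\eta_y=0$ and $\eta_y=1$, and similarly for $\tilde p_y$. For a flip, $\nabla_b\Psi_x=\nabla_bh$. By Lemma 3.8 and (3.4),
$$\begin{aligned}N^{-2}\frac d{dt}\Big(\sum_x\mathsf H_x-\mathsf H\Big)={}&-\sum_x\sum_{b\not\ni x}E[\hat c_{b,x}(\nabla_bD_xh)^2]\\&-\sum_{b=(x,y)}E[\hat c_b(\tilde p_y-\tilde p_x)\nabla_bh\,D_{xy}h].\end{aligned}\tag{3.12}$$
The first sum comes from the terms $|W_b|H(m_x|m_x')$. Its weights $\hat c_{b,x}$ are bounded above and below. When $h$ is close to $\lambda n_S+\text{const}$ on $S=b\cup\{x\}$, the weight is close to $c_b\chi_x(\lambda)$.

The quantity $\sum_x\mathsf H_x-\mathsf H$ vanishes at $t=0$, and is nonnegative by tensorization of entropy. Also $\|D_{xy}h\|^2\le C\mathcal G_x(h)$ by Lemma 3.7. Integrating (3.12) gives $\int\mathcal G(h)\le C\int\mathcal D(h)$. Hence $|||h|||\le C$.

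**Step 2: local equilibrium.** Write $\operatorname{Av}Z_x=N^{-d}\sum_{x\in\Lambda_N}\int_0^TE[Z_x]dt$. By (2.1) and Lemmas 3.6(a) and 3.7,
$$\operatorname{Av}(D_{x+z}h-D_xh)^2\le C(1+|z|^2)N^{-2}.$$
The variables $\eta_y-p_y(D_yh)$ are centred, and their covariances are $O(\|D_{yz}h\|)$. By the law of large numbers for $\alpha$, the density in $Q(x,aN)$ is therefore close to $\rho(D_xh)$ in $\operatorname{Av}$-probability, as $N\to\infty$ and then $a\to0$. The hydrodynamic limit now gives $\operatorname{Av}|D_xh-\lambda(t,x/N)|\to0$.

Consequently the conditional law of any fixed box around $x$, given all other spins, approaches $\pi_{\lambda(t,x/N)}$. Call $Z(t,X,\alpha,\eta)$ a *test function* if it is continuous and local, and put $Z_x=\tau_xZ(t,x/N)$. By the ergodic lemma [MO, Lemma 3.5], almost surely $\operatorname{Av}Z_x\to\iint\langle Z\rangle$ for every test function.

**Step 3: two-scale limits.** Suppose $\operatorname{Av}U_x^2$ is bounded. Along a subsequence there is a square integrable $U$ such that $\operatorname{Av}U_xZ_x\to\iint\langle UZ\rangle$ for all test functions. By Step 2, taking this limit commutes with shifts and with the operators $D_z$.

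Let $|||F|||$ be bounded. The limits of $ND_{x,x+z}F$ and $N(D_{x+z}F-D_xF)$ are then the derivatives of a formal potential $\psi(t,X)$, with $\iint\|\psi\|_\lambda^2\le C\limsup|||F|||^2$. The second bound of Lemma 3.7 passes to the limit. So for almost every $(t,X)$ the hypothesis of Lemma 5.1 holds, and $\psi\in\mathcal H_{\lambda(t,X)}$.

If $D_xF$ is bounded, its limit is invariant under shifts and under changes of spins. By ergodicity it is a function $\bar u(t,X)$. Summation by parts shows that $\psi$ has slope $\nabla\bar u$. For an observable $F=w$, the flips in $\mathcal D(w)$ make the boundary terms vanish, so $\bar u\in L^2(0,T;H^1_0)$.

**Step 4: the limit of $h$.** Let $\theta$ be the potential obtained from $h$. Its slope is $\nabla\lambda$. For a trial function $V$ with $\phi=0$, both $V$ and $\partial_tV$ are $O(N^{d-1})$. Hence $N^{2-d}\int\sum_bE[J_b\nabla_bV]dt\to0$, that is, $\iint\mathcal E(\theta,\zeta^V)=0$. By Proposition 3.1, $\theta=\theta^{\nabla\lambda}$.

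Test the variational formula for $\mathsf H_T$ with $\sum_x(\lambda(T,x/N)-\gamma_x)\eta_x$, and use the hydrodynamic limit and (2.2). This gives
$$\liminf N^{-d}\mathsf H_T\ge-\iint\sigma\nabla\lambda\cdot\nabla(\lambda-\gamma).$$
The last term of (3.4), integrated and divided by $N^d$, tends to $\iint\sigma\nabla\lambda\cdot\nabla\gamma$. Therefore
$$\limsup N^{2-d}\int_0^T\sum_bE[\hat c_b(\nabla_bh)^2]dt\le\iint\sigma|\nabla\lambda|^2=\iint\mathcal E(\theta,\theta).$$
Expanding the square, we get $\limsup N^{2-d}\int\mathcal D(h-V)\,dt\le C\delta(V,\lambda)^2$. Thus $N\nabla_bh$ converges strongly.

We may now pass to the limit in the last sum of (3.12). The rescaled time integral of the first sum has upper limit at most $-\iint\mathcal C(\theta,\theta)$. This equals $\iint\mathcal F(\theta,\theta)$ by Proposition 3.1(a). Expanding the square again gives the bound on $\mathcal G(h-V)$. ∎

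### 3.4. Proof of Proposition 3.3

**Step 1: transport of the field.** The variables
$$\xi_x(\lambda)=\chi_x(\lambda)\big(1-2p_x(\lambda)-\chi'(\lambda)/\chi(\lambda)\big)$$
are i.i.d., bounded and centred. Let $\mathsf G_N$ be the fundamental solution of the lattice Laplacian, smoothly cut off at distance $N^{5/6}$. Let $\kappa_{x,i}$ be the $i$-th forward difference of $\mathsf G_N*\xi$. Then
$$\sum_i(\kappa_{x,i}-\kappa_{x-e_i,i})=\xi_x+O(N^{-1})$$
almost surely, uniformly in $|x_1|\le2N$ and in $\lambda$. Indeed, the error is the convolution of $\xi$ with a kernel of $\ell^2$ norm $O(N^{-5/4})$, so Hoeffding's inequality applies.

Since $d\ge3$, the kernel of $\kappa$ has bounded $\ell^2$ norm. So $\hat\kappa_x=1+\max_i\|\kappa_{x,i}\|_{C^2[-M,M]}$ has Gaussian tails, uniformly in $N$. Put
$$R_x=\max_{|z_1|\le2N}(\hat\kappa_z-|x-z|/10).$$
Moment bounds, the finite range of dependence and the Borel–Cantelli lemma give the following, almost surely:

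- $R_x\le N^{1/10}$ for large $N$;
- the spatial average of every power of $R_x$ is eventually bounded by a deterministic constant;
- in these averages, $R_x$ is approximated by shifts of local functions of $\alpha$, obtained by truncating the kernel.

Let $P_x$ be the probability on sites proportional to $(1-|\cdot-x|/2R_x)_+$. Then $|P_x-P_{x+e_i}|\le CR_x^{-d-1}$. Define
$$a(x,y;\lambda)=\xi_x\big(1_{y=x}-P_x(y)\big)+\sum_i\kappa_{x,i}\big(P_x(y)-P_{x+e_i}(y)\big).$$
For $y\ne x$, its $C^2$ norm in $\lambda$ is at most $C\hat a(x,y)$, where $\hat a(x,y)=R_x^{-d}1_{|x-y|\le4R_x}$. Because $R$ is $\frac1{10}$-Lipschitz, both the row sums and the column sums of $\hat a$ are bounded. Summation by parts gives
$$\sum_ya(x,y)=0,\qquad\sum_xa(x,y)=\xi_y+O(N^{-1}).\tag{3.13}$$

**Step 2: the functional.** It depends on parameters $\varepsilon,K,\vartheta$, chosen below. Give weight $t_1=\varepsilon$ to the scale $\ell=1$, and weight $t_\ell=(1-\varepsilon)/K$ to each scale $\ell=2,4,\dots,2^K$. For a cube $B$ of side $\ell$ let
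$$\Phi_B=t_\ell\,\ell^{-d}\operatorname{Var}_{\tilde m}(w),$$
where $\tilde m$ is the product of the marginals of $m$. For an ordered pair $x\ne y$, take $B=\{x,y\}$, and let $\tilde\lambda_x,\tilde\lambda_y$ be the chemical potentials of the two marginals of $m$. Let
$$\Phi_{xy}=-a(x,y;\tilde\lambda_x)\;\vartheta\sin\Big(\frac{\tilde\lambda_y-\tilde\lambda_x}\vartheta\Big)\;m\big((D_xw)^2\big).$$
Set $\mathcal J(w,w)=\sum_BE\Phi_B+\sum_{x\ne y}E\Phi_{xy}$. If $\vartheta$ is small compared with $\varepsilon$, then $\mathcal J$ is comparable to $\mathcal N$.

Let $Q_x=Q(x,2^K+1)$ and
$$\mathfrak e_S=N^{-2}+\omega_S(h)^2+\sum_{z\in S}\sum_{b\not\ni z}(\nabla_bD_zh)^2 .$$
With $n_0$ a large exponent and $S=\{x,y\}\cup\bar b$, define
$$\mathcal R(w)=\sum_{x\in\Lambda_N}E\big[|w|^2_{Q_x}\mathfrak e_{Q_x}\big]+\sum_{x\ne y}\ \sum_{b\cap\{x,y\}\ne\emptyset}\hat a(x,y)\,E\Big[|w|_S^2\big(\mathfrak e_S+R_x^{n_0}(\nabla_bh)^2\big)\Big].$$

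We call an error *admissible* if it is bounded by a constant, which may depend on the parameters, times $\mathcal R(w)$ plus the sum of the terms
$$E\big[\omega_{Q_x}(h)\,\omega_{Q_x}(w)\,|w|_{Q_x}\big],\qquad\hat a(x,y)\,E\Big[|w|_S\big(|\nabla_bh|\,\omega_S(w)+\omega_S(h)|\nabla_bw|\big)\Big].$$
Apply Young's inequality, putting the weight $R_x^{n_0}$ on $(\nabla_bh)^2$ and $R_x^{-n_0}$ on $\omega_S(w)^2$. By (3.7), an admissible error is at most $\varepsilon'(\mathcal D+\mathcal G)(w)+C_{\varepsilon'}\mathcal R(w)$ for every $\varepsilon'>0$.

We now add up the terms $T_b$ of Lemma 3.8.

**Step 3: moves disjoint from the set.** In (3.8), the expressions in braces are admissible. The other terms are nonnegative for cubes, and the singletons alone give at least $c\varepsilon\mathcal G(w)$. The pairs give at least $-C\vartheta\mathcal G(w)$.

**Step 4: the terms $E[J_b\nabla_b\Psi]$ for moves meeting the set.** Suppose that $m=\pi_\lambda$ and $w=un_B+\text{const}$. Up to constants, the first variations are then
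$$\Psi_B=u^2t_\ell\ell^{-d}\sum_{z\in B}(1-2p_z)\eta_z,\qquad\Psi_{xy}=-u^2a(x,y;\lambda)\Big(\frac{\eta_y}{\chi_y}-\frac{\eta_x}{\chi_x}\Big).$$
For a bond $b=(x',y')$, take $\lambda$ and $u$ to be the values of $D_{x'}h$ and $D_{x'}w$ at $\eta_{y'}=0$. We use these same values for every set that meets $b$. The formulas above then give $\nabla_b\Psi$ up to $C(\omega_S(h)|w|_S^2+\omega_S(w)|w|_S)$. Here $S=Q_{x'}$ for cubes, while for pairs $S=\{x,y\}\cup b$ and there is an extra factor $\hat a(x,y)$. Since $|J_b|\le C|\nabla_bh|$, these errors are admissible.

By (3.13), in the sum of the main terms the coefficient of $u^2\eta_z$, for $z\in b$, is
$$1-2p_z-\xi_z/\chi_z+O(N^{-1})=\chi'(\lambda)/\chi(\lambda)+O(N^{-1}).$$
The leading part does not depend on $z$, so $\nabla_b$ annihilates it. What remains is admissible. For a flip we take $u=0$. This is allowed because $S$ contains a ghost site, so that $|w|_S\le\omega_S(w)$.

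**Step 5: the terms $-2E\Phi(m;w,L_bw)$ for moves meeting the set.** For pairs these are admissible, since $|\tilde\lambda_y-\tilde\lambda_x|\le C\omega_S(h)$.

For cubes, pick $x\in b$ and condition on the spins outside $Q_x$. At an admissible cost we replace the conditional law by $\pi_\lambda$, where $\lambda$ is one of the values of $D_xh$, or $\lambda=\gamma_x$ for a flip. Let $E_B$ be the $\pi_\lambda$-average over the spins in $B$. By reversibility we obtain
$$2c_b\sum_\ell t_\ell\,\ell^{-d}\sum_{B\cap b\ne\emptyset}\pi_\lambda\big(\nabla_bw\,\nabla_b(w-E_Bw)\big),$$
where for a flip $c_b$ is the mean creation rate. For a flip this equals $2c_b\pi_\lambda((\nabla_bw)^2)$. For a bond $b=(x,y)$,
$$\ell^{-d}\sum_{B\cap b\ne\emptyset}\nabla_b(w-E_Bw)=\nabla_bw+\frac{Z_\ell}\ell,\qquad Z_\ell=\nabla_bw-\operatorname*{mean}_{B\ni x,\,B\not\ni y}E_BD_yw+\operatorname*{mean}_{B\ni y,\,B\not\ni x}E_BD_xw .$$
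By (2.1) and the Efron–Stein inequality,
$$\pi_\lambda(Z_\ell^2)\le C\sum_{z\in b}\ \sum_{0<|z'-z|\le\ell}\pi_\lambda\big((D_{zz'}w)^2\big),$$
with $C$ independent of $\ell$. Use Young's inequality, and Jensen's inequality over the scales $\ell\ge2$. Then return from $\pi_\lambda$ to $\mu_t$, again at an admissible cost, and apply Lemma 3.7 to $D_zw$. The total of this step is at least
$$c\,\mathcal D(w)-C(\varepsilon^2+K^{-1/2})\,\mathcal G(w),$$
up to admissible errors, with $c$ and $C$ independent of the parameters.

Altogether the coefficient of $\mathcal G(w)$ is $c\varepsilon-C(\varepsilon^2+K^{-1/2}+\vartheta)$. Choose $\varepsilon$ small, then $K$ large, then $\vartheta$ small, and finally $\varepsilon'$ small. This proves (3.2).

**Step 6: the remainder.** By (3.7) and the bounds on the row and column sums of $\hat a$,
$$N^2\int_0^T\mathcal R(w)\,dt\le C|Dw|_\infty^2\Big(N^2\int_0^T\mathcal G(h)\,dt+\sum_bR_b^Cs_b^2\Big),$$
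where $R_b$ is the value of $R$ at a site of $b$. This is at most $C|Dw|^2_\infty N^d$ by Proposition 3.2, Lemma 3.9 and Hölder's inequality.

We turn to (3.3). The pairs with $R_x>R_0$ involve only a set of sites whose density tends to zero as $R_0\to\infty$. Their contribution vanishes in that limit. For the terms $s_b^2$ this follows from Lemma 3.9. For the terms $\mathcal G_z(h)$ it follows from the approximation in Proposition 3.2.

In the remaining terms we make three replacements:

- $h$ by a trial function $V$, with an error that vanishes with $\delta(V,\lambda)$;
- the weights by continuous majorants evaluated at local approximations of $R_x$;
- $|w|_S$ by $|D_xw|$, which is possible because $|||w|||$ is bounded.

We are left with $\operatorname{Av}(1_{t\ge s}(D_xw)^2Z_x)$ for a test function $Z$. Since $D_{x+z}w-D_xw\to0$ for fixed $z$, we may average $Z$ over a large box. By local equilibrium we may then replace it by $\langle Z\rangle$.

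As $\delta(V,\lambda)\to0$, $\langle Z\rangle$ converges in $L^1(dt\,dX)$ to the same expression computed with $\theta^{\nabla\lambda}$. By (3.7), Proposition 3.1(a),(d) and the moments of $R$, that expression is at most $C(1+|\nabla\lambda|^2)\le C$, uniformly in $R_0$. This proves (3.3). ∎

### 3.5. Proof of Proposition 3.4

**Step 1: reduction to single sites.** For a cube $B$, consider the linear form in $F$
$$\operatorname{Cov}_{\tilde m}(w,F)-\sum_{x\in B}m\big(\chi_x(D_xh)D_xw\,D_xF\big).$$
It vanishes on constants. It vanishes identically when $m=\pi_\lambda$ and $w$ is affine in $n_B$. So it can be written as $\sum_{x\in B}m(Y^B_xD_xF)$, where $Y_x^B$ is smooth in $m$, linear in $w$, and bounded by $C(\omega_B(w)+|w|_B\,\omega_B(h))$. The pair terms already have this form. Hence
$$\mathcal J(w,F)=\sum_xE\big[(\chi_x(D_xh)D_xw+Y_x)D_xF\big].$$
For moves meeting the set we use the bound on $Y^B_x$ itself, and for the other moves we use its smoothness. This gives
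$$\sum_x\big(\|Y_x\|^2+\mathcal D(Y_x)\big)\le C(\mathcal D+\mathcal G+\mathcal R)(w).$$

Pass to a subsequence along which $NY_x$, $D_xw$ and the derivatives of $w$ have two-scale limits $Y$, $\bar u$ and $\psi$. Then $|\bar u|\le B_0$ and $\iint(\|Y\|_1^2+\|\psi\|_\lambda^2)\le CB_0^2$. Write $\zeta=\zeta^V$ and $\theta=\theta^{\nabla\lambda}$. In the rest of this proof, time integrals run over $[s,T]$.

Off $\Gamma_N$ we have $N^2D_xLV=N\tau_x(D_0L\zeta)+O(1)$. On $\Gamma_N$ this quantity is $O(N)$, and those sites contribute $O(N^{-1/2})$ by Cauchy–Schwarz. So the terms containing $Y_x$ converge to $\iint\langle YD_0L\zeta\rangle$. This is $O(B_0\delta(V,g))$ by Proposition 3.1(c). The remaining term containing $\partial_tV$ converges to $\iint\chi\,\bar u\,\partial_t\phi$.

**Step 2: the main term.** It remains to treat $\sum_{b,z}E[\chi_z(D_zh)D_zw\,D_zL_bV]$. Flips do not contribute, since $L_bV=0$ for them. For a bond $b=(x,y)$ and any function $Z$,
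$$E[ZW_b\mid\text{spins off }b]=Z|_{(\eta_x,\eta_y)=(1,0)}\,J_b-\check c_b\nabla_bZ,\tag{3.14}$$
where $\check c_b$ is the conditional mean rate of jumps from $y$ to $x$. Like $\hat c_b$, it approaches $c_b$. Write $u=D_xw$.

For $z\notin b$ we have $D_zL_bV=W_bD_z\nabla_bV$, which vanishes unless $z$ is within bounded distance of $b$. Take $Z=\chi_z(D_zh)D_zw$. To first order, (3.14) equals
$$-c_b\big[\chi_zD_z\nabla_bw+u\,(\chi_z\nabla_bh+\chi_z'D_z\nabla_bh)\big],$$
and this multiplies $D_z\nabla_bV$.

For $z\in b$ use the identity $E[\chi_z(D_zh)D_zw\,D_zF]=E[(\eta_z-p_z(D_zh))D_zw\,F]$. Take $Z=\sum_{z\in b}(\eta_z-p_z(D_zh))D_zw$. To first order, (3.14) equals
$$-c_b\big[\nabla_bw+(p_y-p_x)D_{xy}w+u\,\big((1-p_x-p_y)\nabla_bh+(\chi_y-\chi_x)D_{xy}h\big)\big],$$
and this multiplies $\nabla_bV$.

The neglected terms are quadratic in $\omega_S(h)$ and $\omega_S(w)$, for sets $S$ of bounded diameter. They contribute $O(N^{-1})$, because $\nabla_bV=O(N^{-1})$. The derivatives of $h$ converge strongly by Proposition 3.2, so we may pass to the limit in their products with $u$. Using (3.1), the limit is
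$$-\iint\Big[(\mathcal E+\mathcal F+\mathcal C)(\zeta,\psi)+\bar u\,\big(\beta(\theta,\zeta)+\mathcal E(\theta,\mathsf K\zeta)\big)\Big].$$
The last term is zero, because $\mathsf K\zeta$ has slope zero.

Replace $\zeta$ by $\theta^{\nabla g}$ and $\phi$ by $g$, at a cost $CB_0\delta(V,g)$. Note that $\nabla\lambda=0$ almost everywhere on the set where $\lambda(t,X)$ lies in a given null set. By Proposition 3.1(a),(b), what is left is
$$\iint\big[\chi\bar u\,\partial_tg-\sigma\nabla g\cdot\nabla\bar u-\bar u\,\sigma'\nabla\lambda\cdot\nabla g\big]=\iint\bar u\,[\chi\partial_tg+\sigma\Delta g]=0 .$$
Here we used $\bar u\in L^2(0,T;H_0^1)$ and (2.3). ∎

## 4 Proof of the main results

For a time-dependent function $w$, let
$$\mathcal M^w_t=w_t(\eta(t))-w_0(\eta(0))-\int_0^t(\partial_s+N^2L)w_s(\eta(s))\,ds .$$
This is a martingale with bracket $N^2\int_0^t\sum_b|W_b|(\nabla_bw)^2ds$. If $v$ solves $(\partial_t+N^2L)v=0$ with $v_T=F$, then
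$$F(\eta(T))-\mu_T(F)=\big(v_0(\eta(0))-\nu(v_0)\big)+\mathcal M_T^v.\tag{4.1}$$
By the Efron–Stein inequality for $\nu$, for any $w$,
$$\operatorname{Var}\big(w_0(\eta(0))+\mathcal M^w_T\big)\le C\big(\mathcal N(w_0)+N^d|||w|||^2\big).\tag{4.2}$$

**Proof of Theorem 2.2.** By Lemma 3.5, $|Dv|_\infty=\max|D_xF|$. Integrating (3.2) gives
$$\mathcal N(v_0)+N^d|||v|||^2\le CN^d\max|D_xF|^2.\tag{4.3}$$
Now use (4.1) and (4.2). The same constants work for every terminal time $t\le T$. ∎

**Proof of Theorem 2.1.** Take $F=\sum_xG(x/N)\eta_x$. Let $V$ be a trial function with $\delta=\delta(V,g)\le1$ and with $\phi$ bounded independently of $\delta$. Put $w=v-V$. By (4.3), for large $N$ the quantity $|Dw|_\infty+|||w|||$ is bounded by a constant independent of $V$. By the trace theorem, $\limsup N^{-d}\mathcal N(w_T)\le C\delta^2$.

Let $y(s)=\limsup N^{-d}\mathcal N(w_s)$. Integrate (3.2) from $s$ to $T$, and apply (3.3) and Proposition 3.4. This gives
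$$y(s)\le C\delta+C\int_s^Ty(t)\,dt .$$
By Gronwall's lemma $y\le C\delta$. Then (3.2) also gives $\limsup|||w|||^2\le C\delta$. By (4.1) and (4.2), the $L^2$ distance between $\mathcal Y_T^N(G)$ and
$$N^{-d/2}\big(V_0(\eta(0))-\nu(V_0)\big)+N^{-d/2}\mathcal M^V_T\tag{4.4}$$
has upper limit at most $C\sqrt\delta$.

Up to an error $O(N^{-1})$ in $L^2$, the first term of (4.4) is a normalized sum of bounded independent variables. It converges to a Gaussian of variance $\int\chi(\gamma)\phi_0^2$.

The martingale $N^{-d/2}\mathcal M^V$ has jumps of size $O(N^{-1-d/2})$. Its bracket is a space-time average of a bounded local function. By local equilibrium, the bracket at time $t$ converges in $L^1$ to the deterministic limit $2\int_0^t\!\int_\Lambda\mathcal E(\zeta^V,\zeta^V)$. By the martingale central limit theorem, the martingale converges to a Gaussian process that is independent of the limit of the first term.

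As $\delta\to0$, the total variance tends to (2.4) by Proposition 3.1(a). For several times and test functions, stop each martingale at its own terminal time. The cross brackets converge in the same way. The approximation (4.4) holds in $L^2$, so the covariances converge too. ∎

**Proof of Corollary 2.3.** By (2.3),
$$\frac d{ds}\int_\Lambda\chi gg'=\int_\Lambda\big[\partial_s\chi\,gg'+\nabla\sigma\cdot\nabla(gg')+2\sigma\nabla g\cdot\nabla g'\big].$$
Integrate over $[0,t]$ and compare with (2.4). In the stationary case, $S_s$ is self-adjoint in $L^2(dX/\mathsf D(\bar\lambda))$ and decays exponentially in $H_0^1$. This gives the limit $t\to\infty$. ∎

## 5 Appendix

We prove Proposition 3.1. Write $\bar\eta_A=\prod_{z\in A}(\eta_z-p_z)$ and $\chi_A=\prod_{z\in A}\chi_z$. A *formal potential* is a series $\sum_A\hat\theta(A)\bar\eta_A$ over finite nonempty sets, taken modulo multiples of $\sum_x\eta_x$. We require that $\hat\theta(A)$ for $|A|\ge2$, and the increments $\hat\theta(\{y\})-\hat\theta(\{x\})$, be stationary square integrable functions of $\alpha$. The mean of the increments is the slope.

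For $b=(x,y)$ and $A\cap b=\emptyset$, the coefficient of $\bar\eta_A$ in $\nabla_b\theta$ is
$$\hat\theta(A\cup y)-\hat\theta(A\cup x)+(p_y-p_x)\hat\theta(A\cup b).\tag{5.1}$$
The forms $\mathcal E$ and $\mathcal F$ are the expected sums of the squares of (5.1), with weights $c_b\chi_A$ and $c_b|A|\chi_A$ respectively.

**Lemma 5.1.** *A formal potential belongs to $\mathcal H_\lambda$ if $(\mathcal E+\mathcal F)(\theta,\theta)<\infty$ and*
$$\liminf_{\ell\to\infty}\ \ell^{-2}\sum_{0<|z|\le\ell}\langle(D_{0z}\theta)^2\rangle=0 .$$

*Proof.* Multiply $\hat\theta(A)$ by $t(A)=(1-\operatorname{diam}A/\ell)_+$. Then (5.1) is multiplied by $t(A\cup x)$, up to an error bounded by
$$C\ell^{-1}\big(|\hat\theta(A\cup y)|1_{A\ne\emptyset}+|\hat\theta(A\cup b)|\big)\,1_{\operatorname{diam}(A\cup b)\le\ell}.$$
The main part converges by dominated convergence. The squared norm of the error is at most $C\ell^{-2}\sum_{0<|z|\le\ell}\langle(D_{0z}\theta)^2\rangle$. So $\theta$ is a limit of potentials of finite range.

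For these, the coefficients with $|A|\ge2$ can be approximated by local continuous functions of $\alpha$. By the mean ergodic theorem, the centred increments can be approximated by increments of such functions. ∎

**Construction, and proof of (a).** Let $\mathsf N$ multiply $\hat\zeta(A)$ by $|A|$. It preserves the slope. For $\zeta$ of finite range, (5.1) gives
$$\mathcal E(\theta,\mathsf N\zeta)=(\mathcal E+\mathcal F+\mathcal C)(\theta,\zeta).\tag{5.2}$$

Let $\mathcal V_\ell$ be the space of potentials whose coefficients vanish on sets of diameter larger than $\ell$. This space, and the slope on it, do not depend on $\lambda$. It is stable under $\mathsf N$, and $\mathsf K$ maps it into its subspace of slope zero. On $\mathcal V_\ell$ we have $\mathcal F\le C_\ell\mathcal E$, so $\mathcal E$ is coercive by Lemma 3.7. Hence $\mathcal E$ has a unique minimizer $\theta_\ell$ of slope $q$ in $\mathcal V_\ell$, and it depends smoothly on $\lambda$.

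Test the minimizer with $\mathsf N\theta_\ell-\theta_\ell$. By (5.2),
$$\mathcal F(\theta_\ell,\theta_\ell)=-\mathcal C(\theta_\ell,\theta_\ell).\tag{5.3}$$
By Lemma 3.7, $|\mathcal C(\theta,\zeta)|\le C\mathcal E(\theta,\theta)^{1/2}\mathcal F(\zeta,\zeta)^{1/2}$. Therefore $\|\theta_\ell\|_\lambda\le C|q|$.

The spaces $\mathcal V_\ell$ increase, so $\theta_\ell$ is Cauchy for $\mathcal E$. It converges weakly in $\mathcal H_\lambda$ to a potential $\theta^q$. This limit has slope $q$, has energy $\sigma|q|^2$, and is $\mathcal E$-orthogonal to the potentials of slope zero. It is unique, because $\mathcal E(\zeta,\zeta)=0$ implies $\mathcal F(\zeta,\zeta)=0$. Statement (a) follows from (5.2) for local $\zeta$, and then by continuity.

Passing to the limit in (5.3) and using (a) gives $\mathcal F(\theta_\ell,\theta_\ell)\to\mathcal F(\theta^q,\theta^q)$. So $\theta_\ell\to\theta^q$ strongly in $\mathcal H_\lambda$. By dominated convergence, and by approximating the coefficients of $\theta_\ell$, we obtain the trial functions announced in Section 3.1.

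**Proof of (b).** We have $c_b'=c_b(1-p_x-p_y)$ and $\partial_\lambda\pi_\lambda(F)=\sum_z\chi_z\pi_\lambda(D_zF)$. Moreover,
$$\pi_\lambda(D_z(FF'))=\pi_\lambda\big(FD_zF'+F'D_zF+(1-2p_z)D_zF\,D_zF'\big).$$
Together with (3.1), this gives for fixed $\theta\in\mathcal V_\ell$
$$\partial_\lambda\mathcal E(\theta,\theta)=\beta(\theta,\theta)+2\mathcal E(\theta,\mathsf K\theta).$$
At the minimizer the last term vanishes. So the minimum has derivative $\beta(\theta_\ell,\theta_\ell)$, which is bounded uniformly in $\ell$ and converges to $\beta(\theta^q,\theta^q)$. Integrate in $\lambda$, let $\ell\to\infty$, and polarize.

**Proof of (c).** For local $\zeta$,
$$\langle YD_0L\zeta\rangle=-\sum_{b\not\ni0}\langle c_b\nabla_bY\,D_0\nabla_b\zeta\rangle+\sum_{b\ni0}\langle Y\,(D_0W_b)\,\nabla_b\zeta\rangle.\tag{5.4}$$
The right side is bounded by $C\|Y\|_1\|\zeta\|_\lambda$, so it extends to $\zeta\in\mathcal H_\lambda$. For local $Y$ it equals $-\mathcal E\big(\zeta,\sum_x\tau_x(\bar\eta_0E_{\{0\}}Y/\chi_0)\big)$, which is zero for $\zeta=\theta^q$.

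It remains to see that local functions are dense for $\|\cdot\|_1$. Use the truncation of Lemma 5.1 with $t(A\cup\{0\})$. The squared norm of the error is at most $C\ell^{-2}\sum_{|z|\le\ell}\langle(D_zY)^2\rangle$. This has lower limit zero by Lemma 3.7.

**Proof of (d).** Let $\theta=\theta^q$, and let $B$ be a cube. The function $F=\theta-\Pi_B\theta$ is determined by the $\nabla_b\theta$ with $b\subset B$. It satisfies $\|F\|_1<\infty$ and $E_BF=0$. So $F=\sum_{x\in B}\bar\eta_xY_x$, with $Y_x$ independent of $\eta_x$ and $\|Y_x\|_1<\infty$.

The right side of (5.4) vanishes for $\zeta=\theta$, also when $Y$ is multiplied by a bounded function of $\alpha$. Hence, almost surely,
$$\sum_bc_b\,\pi_\lambda(\nabla_bF\,\nabla_b\theta)=0 .$$
A bond inside $B$ contributes $c_bs_b^2$, where now $s_b^2=\pi_\lambda((\nabla_b\theta)^2)$. A bond outside $B$ contributes a nonnegative term, because $\nabla_b$ commutes with the projection $\Pi_B$. For a crossing bond, the coupling that led to (3.11) gives
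$$\pi_\lambda\big((\nabla_b\Pi_B\theta)^2\big)\le\frac C{|B|}\sum_{z\in B}\pi_\lambda\big((\nabla_{yz}\theta)^2\big).$$
As in Lemma 3.9, $s$ therefore satisfies (3.9) on every cube. Gehring's lemma on large cubes and the ergodic theorem give (d). ∎
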